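\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,times}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{observation}[lemma]{Observation}
\newcommand{\tO}{\tilde{O}}
\newcommand{\poly}{\mathrm{poly}}

\title{Connected Components on a PRAM\\ Below the $\log\log n$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized ARBITRARY CRCW PRAM algorithm that finds the connected components of a graph with $n$ vertices, $m$ edges and maximum component diameter $d$ in $O(\log d+(\log\log_{m/n}n)^{2/3})$ time and $O(m)$ work, with high probability.\footnote{Throughout, $2n\le m\le n^2$ and $d\ge2$, logarithms are binary, and $\log\log_{m/n}n$ is read as $1$ when it is smaller than $1$. Sparser graphs can be padded with loops. \emph{With high probability} (w.h.p.) means with probability $1-n^{-\Omega(1)}$.}

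This improves the time, the work and the success probability of the $O(\log d+\log\log_{m/n}n)$-time algorithm of Liu, Tarjan and Zhong [SPAA'20]. To our knowledge, the additive $\log\log n$ term had not been beaten on general graphs even in the stronger MPC model with sublinear local and linear total memory. Linear work in sublogarithmic time was known for graphs with a large spectral gap.

Earlier algorithms pass through $\log\log n$ levels of contraction, one after another. We preprocess random samples of the input at all densities simultaneously. Because the diameter is small, these samples let the main computation skip many levels in each step.
\end{abstract}

\section{Introduction}

Finding connected components is one of the oldest problems in parallel computing. Shiloach and Vishkin \cite{SV82} solved it in $O(\log n)$ time on a CRCW PRAM, and Gazit \cite{Gaz91} and Halperin and Zwick \cite{HZ96} reached the same time with linear work. In the worst case little more is possible, since $\Omega(\log n/\log\log n)$ time is needed with polynomially many processors \cite{BH89}.

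Much more is possible when every component has diameter at most $d$ for a small $d$. In the massively parallel computation (MPC) model, Andoni et al.\ \cite{ASS18} obtained $O(\log d\,\log\log_{m/n}n)$ rounds, and Behnezhad et al.\ \cite{BDE19} obtained $O(\log d+\log\log_{m/n}n)$. Liu, Tarjan and Zhong \cite{LTZ20} achieved the latter bound on a PRAM with $O(m)$ processors. Their algorithm does superlinear work, and its failure probability is $1/\poly((m\log n)/n)$.

Later work has kept the additive term on general graphs. The MPC bound was made deterministic \cite{CC22,FGG22}. Farhadi, Liu and Shi \cite{FLS24} gave a linear-work PRAM algorithm with time $O(\log(1/\gamma)+\log\log n)$, where $\gamma$ is the least spectral gap of a component. For forests, Balliu et al.\ \cite{BLM23} obtained $O(\log d)$ MPC rounds. The term $\log d$ is necessary under the one-cycle versus two-cycles conjecture \cite{BDE19,CC22}. The status of the other term has remained open \cite{CC22,BLM23}:

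\begin{quote}
\emph{With only linear space, do general graphs of small diameter require $\log\log n$ parallel time?}
\end{quote}

We show that they do not, even on a PRAM and even with linear work.

\subsection{Computation Models and Main Results}

An ARBITRARY CRCW PRAM has synchronous processors that share a memory of $O(\log n)$-bit words. Simultaneous reads and writes are allowed. Among simultaneous writes to one cell, an adversary chooses the one that takes effect. A processor can do word arithmetic or draw a random word in unit time. The \emph{work} is the sum, over all steps, of the number of processors employed.

\begin{theorem}[Connected Components]\label{main}
There is an ARBITRARY CRCW PRAM algorithm with $O(m)$ processors and $O(m)$ words of memory that, w.h.p., computes the connected components of any graph in
\[
O\big(\log d+(\log\log_{m/n}n)^{2/3}\big)
\]
time and $O(m)$ work. The algorithm is not given $d$.
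\end{theorem}

For sparse graphs the time is $o(\log\log n)$ whenever $d=\log^{o(1)}n$. This is the whole range in which the bound of \cite{BDE19,LTZ20} is not already $O(\log d)$. The conditionally optimal time $O(\log d)$ now holds for all $d\ge 2^{(\log\log n)^{2/3}}$. Since $d=O(\gamma^{-1}\log n)$, Theorem~\ref{main} also implies the bound of \cite{FLS24}.

An MPC with $n^{\epsilon}$ words per machine simulates a CRCW step in $O(1)$ rounds, with total memory linear in the processors and memory of the PRAM \cite{GSZ11}. This gives the following.

\begin{corollary}[MPC]
For every constant $\epsilon>0$, connected components can be computed w.h.p.\ in $O(\log d+(\log\log_{m/n}n)^{2/3})$ MPC rounds with $O(n^\epsilon)$ words per machine and $O(m)$ words in total.
\end{corollary}

We do not claim that the exponent $2/3$ is best possible, and whether $O(\log d)$ always suffices remains open. For $d=o((\log\log_{m/n} n)^{2/3})$, plain label propagation takes fewer MPC rounds, namely $O(d)$.

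\subsection{Related Work and Technical Overview}

\subsubsection{Related Work}

The algorithms of \cite{ASS18,BDE19,LTZ20} trade vertices for space. A vertex with $b$ words of space either learns its whole neighborhood or finds $b^{\Omega(1)}$ vertices of its component. In the second case it can merge into a random leader, and leaders are rare enough to receive $b^{1+\Omega(1)}$ words each. Each such increase is a \emph{level}, and there are $\Theta(L)$ levels, where
\[
L:=\log\log_{m/n}n .
\]
The potential argument of \cite{BDE19,LTZ20} shows that in each round every part of a path either gets shorter or gains a level. The graph at one level is produced by the level below it, which accounts for the additive $L$. The procedure in \S\ref{sec:climb} is a truncated variant of these algorithms, and its main ideas are theirs.

We borrow several other ideas. Solving a sample and then filtering the remaining edges goes back to Karger, Klein and Tarjan \cite{KKT95}. We analyze such filters with Occam's razor \cite{BEHW87} and with the girth argument for greedy spanners \cite{ADD93}. Our labelings are a relaxed form of 2-hop labels \cite{CHKZ03}, built by ball growing \cite{AP90} and minimum random ranks \cite{Coh97}. On sparse inputs we begin with a contraction routine from \cite{FLS24}.

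\subsubsection{Our Contributions}

\paragraph{Samples start at a high level.}
A sample of $m/w$ edges leaves $w$ words per edge, so the level algorithm can start on it at the level corresponding to $w$. We can afford to do this for many values of $w$ at once. Given a parameter $g$, we compute for each sample a \emph{labeling} in $O(\log d+g^2)$ time. A vertex either receives an \emph{exit}, which is a vertex of its component about $g$ levels above the level that the labeling is meant to serve, or it receives a short list that meets the list of every vertex near it in the sample.

\paragraph{Small diameter makes the samples useful.}
A fixed path almost never survives sampling. But in a breadth-first tree of depth $d$, any $w^{\poly(d)}$ vertices include many with edge-disjoint paths to a common ancestor, and one of those paths survives. This is true however the vertices were obtained. In particular it applies to a neighborhood in a contracted graph that did not exist when the sample was processed.

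We turn this into a constant-time procedure, \textsc{gather}. It moves every vertex either to an exit or to a representative, in such a way that each neighborhood has few distinct representatives once a small fraction of the edges is set aside. The tree appears only in the analysis.

\paragraph{Skipping levels.}
With \textsc{gather}, in each round every part of a path either gets shorter or gains about $g$ levels. The total time is $O(\log d+g^2+L/g)$, and $g=L^{1/3}$ gives the theorem. The same procedure makes almost all edges parallel to a few others. The contraction that does so can be learned from a sample, so the full edge list is read only $O(1)$ times. This gives linear work.

\section{Preliminaries}

\subsection{Framework}

The input $G$ has vertex set $[n]$ and is given as an array of $m$ edges. Graphs may have loops and parallel edges. Every vertex counts as adjacent to itself, and it is \emph{isolated} if it has no other neighbor. An edge $\{u,v\}$ gives two \emph{arcs} $(u,v)$ and $(v,u)$. The first entry of an arc is its \emph{tail} and the second is its \emph{head}.

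A \emph{folding} is a map $\pi$ that sends each vertex to a vertex of the same component of $G$. For a graph or edge list $X$, its image $\pi(X)$ has an edge $\{\pi(u),\pi(v)\}$ for each edge $\{u,v\}$ of $X$. Foldings compose, and they send walks to walks. Hence:

\begin{observation}\label{fold}
A folding maps each component of $G$ onto a connected graph of diameter at most $d$, and it maps distinct components to disjoint vertex sets.
\end{observation}

Our goal is a folding that turns all edges into loops. This condition can be tested in $O(1)$ time.

We assume that $n$ is large and ignore rounding. Very large parameters are stored by their logarithms. The notation $\tO$ hides a power of $\log n$ whose exponent is an absolute constant. Each procedure is run with the time and processors stated for it. If it would exceed them, or if a hashing step of Lemma~\ref{group} fails, the current attempt is abandoned. We intersect only $\tO(1)$ high-probability events, and usually do so without comment.

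\subsection{Building Blocks}

With a polylogarithmic surplus of processors, the usual bookkeeping takes constant time. The techniques are standard, and we include a proof of the form we need.

\begin{lemma}\label{group}
Suppose an array of $x\le\poly(n)$ cells holds items of $O(1)$ words, each with a key. In $O(1)$ time with $\tO(x)$ processors we can do the following, with failure probability $n^{-c}$ for any desired constant $c$.
\begin{enumerate}
\item[(a)] Give the items blocks of processors of requested sizes, if the sizes sum to at most $x$.
\item[(b)] Move the items of each key into a separate array, of length between $y$ and $\tO(y)$ if the key occurs $y$ times.
\item[(c)] Find the least item of each key, and draw uniformly random items of a key using $\tO(1)$ processors per draw.
\end{enumerate}
The outcome does not depend on how concurrent writes are resolved.
\end{lemma}

\begin{proof}
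Up to $y$ distinct keys can be given distinct \emph{names} from a range of size $\tO(y)$. Hash them into $O(\log n)$ tables of $4y$ cells, using independent universal hash functions, and flag each cell that receives two different keys. W.h.p.\ every key has an unflagged cell, and it takes the first one as its name.

For (a), round the requests up to powers of two. For each $i$, name the at most $2x/2^i$ requests of size $2^i$, and use the names as block numbers.

For (b), name the keys, and reserve $c'\log n$ cells for each key and each scale $2^i$, where $c'$ is a large constant. Every item marks each cell of its key and scale $2^i$ with probability $\min\{1,c'2^{-i}\log n\}$. W.h.p.\ the least scale with an unmarked cell lies between $y$ and $O(y\log n)$. Allocate an array by (a), and place the items in it by naming their original positions.

For a random draw, probe $\tO(1)$ random cells of the array and take the first nonempty one. An item fails to be least exactly when, at some bit where it has a $1$, another item of its key has the same earlier bits followed by a $0$. This is tested by naming all pairs of a key and a prefix.
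\end{proof}

Part (b) removes duplicates, compacts arrays, answers batches of membership queries, and estimates counts within a factor $\tO(1)$. Part (c) lets us resolve concurrent writes in favor of the least value. We also use three published results.

\begin{lemma}[\cite{Rag93}]\label{ragde}
At most $k$ items in an array of length $x$ can be moved into an array of length $k^4$ in $O(1)$ time with $x$ processors.
\end{lemma}

\begin{lemma}[\cite{BH91,BH95}]\label{bh}
In $O(\log^*x)$ time and $O(x)$ work and space, w.h.p.\ in $x$, one can construct for a multiset of $x$ integers a hash function that is injective on its distinct values, has range $O(x)$, and is evaluated in $O(1)$ time. Within the same bounds, one can allocate disjoint blocks of $x$ given sizes inside a segment whose length is linear in the sum of the sizes.
\end{lemma}

Thus an array can be freed of duplicates and compacted to within a constant factor in $O(\log^*x)$ time and linear work.

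\begin{lemma}[Stage 1 of \cite{FLS24}]\label{fls}
With $O(m)$ work, w.h.p., $G$ can be contracted to a graph with at most
(a) $n/\log\log n$ non-isolated vertices in $\poly(\log\log\log n)$ time;
(b) $n/\beta$ non-isolated vertices in $O(\log\beta)$ time, for any $\beta\ge\log n$.
\end{lemma}

Lemmas \ref{bh} and \ref{fls} are needed only for sparse inputs, in \S\ref{sec:prepare}.

\section{A Truncated Level Algorithm}\label{sec:climb}

\subsection{Algorithmic Framework}

The procedure \textsc{climb} has parameters $M\ge\sqrt n$ and $b\ge64$, a top level $I$, and a number of rounds $T=O(\log n)$ with $I\le T\le b^{1/4}$. Put
\[
b_i:=b^{1.02^i},\qquad N_i:=M/b_i^{12}.
\]
Its input is a graph $X_0$, each edge of which lies within a component of $G$. At most $N_0$ vertices start at level $0$. Only in \S\ref{sec:prepare} are there other vertices, and these start at level $I$. Vertices of level $I$ are \emph{top} vertices.

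Round $t$ turns $X_t$ into $X_{t+1}$. The \emph{peers} of a vertex are its neighbors in $X_t$ of the same level, including itself.

\begin{framed}
\noindent One round of \textsc{climb}. Steps 1--4 apply to each vertex $v$ of level $i<I$.
\begin{enumerate}
\item Make $v$ a \emph{leader} with probability $1/b_i$.
\item Let $v$ pick at random one of $N_ib_i$ blocks of $b_i^{10}$ processors reserved for this level and round (there are none if $N_i<1$). Each picked block is won by one vertex. A winner hashes its peers into a table of $b_i^5$ cells, using its own universal hash function. Call $v$ \emph{crowded} if it wins no block or two distinct peers collide. If $v$ is not crowded, add an edge between every two vertices in its table.
\item Let $f(v)$ be a neighbor of higher level, if there is one. Otherwise let it be a leader among the peers of the peers of $v$, if there is one. Otherwise $v$ is \emph{unattached} and $f(v):=v$.
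\item If $v$ is a leader, or is both crowded and unattached, \emph{promote} it to level $i+1$.
\item Put $f(v):=v$ for top vertices. Let $X_{t+1}$ be the image under $f$ of the current vertices and edges.
\end{enumerate}
\end{framed}

Every edge has a processor, and an added edge keeps the processor that created it. So a round takes $O(1)$ time. All blocks together contain at most $TIM/b\le M$ processors.

For a vertex $x$ of $X_0$, let $x_t$ be its image in $X_t$. The map $x\mapsto x_t$ is a folding. A vertex $v$ \emph{rises} in a round if the new level of $f(v)$ exceeds the old level of $v$. The next statement is read off from the steps.

\begin{observation}\label{quiet}
The level of $x_t$ never decreases. If a vertex $v$ of level $i<I$ does not rise, then $f(v)=v$, it has no neighbor of higher level, and it is not crowded. In particular it has at most $b_i^5$ peers, all of them are in its table, and they become pairwise adjacent.
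\end{observation}

\subsection{Number of Vertices at Each Level}

\begin{lemma}\label{count}
W.h.p., for every $i\ge1$, at most $N_i$ vertices are ever promoted to level $i$.
\end{lemma}

\begin{proof}
Suppose a round starts with at most $N_i$ vertices of level $i<I$. We show that w.h.p.\ at most $N_i/\sqrt{b_i}$ of them are promoted. Since $TN_i/\sqrt{b_i}\le N_ib_i^{-1/4}\le N_{i+1}$, the lemma then follows by induction on rounds.

A promoted vertex (1) is a leader, or (2) wins no block, or (3) has at most $b_i^2$ peers, two of which collide, or (4) has more than $b_i^2$ peers and no leader among the peers of its peers. Each kind has expected number at most $N_i/b_i$. If $b_i\ge n^{0.01}$, Markov's inequality finishes the proof.

Otherwise $N_i\ge n^{0.38}$. The number of each of the first three kinds is dominated by a binomial variable with mean $N_i/b_i$. (For kind (2), reveal the picks one at a time and count those that repeat an earlier pick.) So each of these numbers is at most $2N_i/b_i$ w.h.p.

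W.h.p.\ every vertex with at least $b_i\log^2n$ peers has a leader among them, and then none of its peers is of kind (4). For each remaining candidate $v$, the event that no peer of $v$ is a leader has probability at most $e^{-b_i}$, and it is independent of all but $b_i^2\log^4n$ of the other such events. By Chebyshev's inequality, more than $2N_i/b_i$ of these events occur with probability at most $b_i^4\log^4n/N_i=n^{-\Omega(1)}$. Finally, $8N_i/b_i\le N_i/\sqrt{b_i}$.
\end{proof}

\subsection{Path Shortening}

The lemmas of this subsection hold for all outcomes of the random choices.

\begin{lemma}\label{walk}
Let $a<c\le I$, and take a walk in $X_t$ with at most $k$ vertices, all of level at least $a$. After $7\lceil\log k+c-a\rceil$ or more rounds, the images of its ends are adjacent or both have level at least $c$.
\end{lemma}

\begin{proof}
Give a vertex of level $i$ weight $2^{c-i}$ if $i<c$, and weight $0$ otherwise. We maintain a walk between the images of the ends. While it has at least three vertices, cut it into consecutive windows of three to five vertices.

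Consider a window of positive weight, with least level $i$. If one of its level-$i$ vertices rises, the window loses at least a tenth of its weight. Otherwise, by Observation~\ref{quiet}, all its vertices have level $i$, and its first and third vertices become adjacent. We then delete the second vertex, which removes at least a fifth of the weight.

The total weight starts at no more than $k2^{c-a}$, and $0.9^7<1/2$. So after the stated number of rounds the walk has at most two vertices or has weight $0$. Both properties persist.
\end{proof}

\begin{lemma}\label{ball}
Let $W:=7\lceil\log(R+1)+1\rceil+1$. Suppose that $v$ has level $i<I$ in $X_t$ and does not rise in rounds $t,\dots,t+W-1$. Then, in the subgraph of $X_t$ induced by level $i$, at most $b_i^5$ vertices are within distance $R$ of $v$.
\end{lemma}

\begin{proof}
Let $u$ be such a vertex. By Lemma~\ref{walk} with $a=i$ and $c=i+1$, the image of $u$ is adjacent to $v$ in $X_{t+W-1}$. As $v$ does not rise in that round, the image has level $i$. So $u$ never rose, and the image is $u$ itself. All such $u$ are therefore peers of $v$ in that round, and Observation~\ref{quiet} applies.
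\end{proof}

After the last round we sometimes apply a constant-time folding \textsc{finish}. Call a vertex \emph{minimal} if no neighbor has a smaller identifier. Every vertex adjacent to a minimal vertex is mapped to one, and other vertices are fixed. This collapses every component that is a clique. We write $V^*$ for the image of the top vertices under \textsc{finish}.

\begin{lemma}\label{finish}
Let $T\ge7(\tau+I+1)+I$. Every vertex within distance $2^\tau$ of a top vertex in $X_0$ has a top image in $X_T$. After \textsc{finish}, every component of $X_0$ of diameter at most $2^\tau$ is mapped to a single vertex or into $V^*$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{walk} with $a=0$ and $c=I$, at time $T_0=7(\tau+I+1)$. A non-top vertex with a top neighbor rises in every round, so it is top within $I$ rounds. This proves the first claim. It also proves the second if the image of the component contains a top vertex at time $T_0$. If it contains none, the image is a clique at time $T_0$, and it remains one.
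\end{proof}

\section{Skipping Levels}\label{sec:skip}

\subsection{Setup}

In this section and in \S\S\ref{sec:sparsify}--\ref{sec:shorten} we assume that
\[
\rho:=m/n\ge\log^Cn,
\]
where the constant $C$ is large compared with all exponents hidden in $\tO$. The procedures take an integer $\tau$ with $\max\{2,L^{2/3}\}\le\tau=O(\log n)$. \emph{Their analysis assumes $d\le2^\tau$.} Put
\[
\Delta:=2^\tau,\qquad g:=\lceil\sqrt\tau\,\rceil,\qquad w_j:=\rho^{2^{gj}},\qquad s_j:=w_j^{\Delta^3}.
\]
We call the index $j$ a \emph{tier}. Since $s_{j+1}=s_j^{2^g}$, a tier corresponds to $\Theta(g)$ levels. Let $J$ be the least $j\ge0$ with $s_j^{32}>m$. Then
\begin{equation}\label{balance}
J=O(1+L/g)=O(\tau)\qquad\text{and}\qquad g^2=O(\tau).
\end{equation}
Only tiers $j<J$ are used. If there are any, then $\Delta^3\le\log m$, so $\Delta$ and $2^g$ are $O(\log n)$.

All procedures that take the parameter $\tau$, including their calls to \textsc{climb}, resolve concurrent writes and other free choices in favor of the least value. By Lemma~\ref{group} this costs a factor $\tO(1)$ in processors. Their results are then functions of their inputs and of the random bits they use, and the adversary has no influence on them.

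\subsection{The Labeling}

\begin{lemma}\label{label}
Let $j<J$, and let $H$ consist of $2m/w_j$ independent uniformly random entries of the edge array of $G$. In $O(\tau)$ time with $\tO(m/\sqrt\rho)$ processors we can assign to every vertex $x$ a list $\Lambda(x)$ of at most $s_j$ vertices, including $x$, and to some vertices an \emph{exit}. The list and the exit of $x$ lie in its component, and $s_j$ processors can read them in $O(1)$ time. W.h.p.:
\begin{enumerate}
\item[(a)] there are at most $m/s_{j+1}^{36}$ distinct exits;
\item[(b)] if $x$ has no exit and $y$ is within distance $\Delta$ of $x$ in $H$, then $\Lambda(x)\cap\Lambda(y)\ne\emptyset$.
\end{enumerate}
\end{lemma}

We call the result a \emph{labeling of tier $j$}.

\begin{proof}
Write $w=w_j$ and $s=s_j$. Vertices that are not endpoints of $H$ get $\Lambda(x)=\{x\}$. On the others we run \textsc{climb}, with input $H$, $M=m/\sqrt w$ and $b=w^{1/25}$. There are at most $4m/w\le N_0$ such vertices. Let $I$ be the least level with $b_I\ge s_{j+1}^3$, so $I=O(\tau)$. For $i<I$ put
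\[
q_i:=\min\{b_i^5,\sqrt s\},\qquad R_i:=2\left\lceil\frac{\log b_i^5}{\log q_i}\right\rceil,\qquad W_i:=7\lceil\log(R_i+1)+1\rceil+1 .
\]
If $b_i^5\le\sqrt s$, then $R_i=2$ and $W_i=O(1)$. The other levels satisfy $s^{1/10}<b_i<s^{3\cdot2^g}$. There are $O(g)$ of them, each with $R_i=O(2^g)$ and $W_i=O(g)$. With $T_0:=7(\tau+I+1)$, we run
\[
T:=T_0+2I+\sum_{i<I}W_i=O(\tau+g^2)=O(\tau)
\]
rounds, and we store every $X_t$ and every $x_t$. If $x_T$ is top, it is the exit of $x$. Lemma~\ref{count} gives (a).

\emph{The lists.} Do the following in parallel for all $t\le T$ and $i<I$. Let $B_t(v,r)$ be the ball of radius $r$ around $v$ in the subgraph of $X_t$ induced by level $i$. Compute these balls for all $r\le R_i$ in $O(\log R_i)$ steps, starting from $r\le1$ and using
\[
B_t(v,r)=\bigcup_{u\in B_t(v,\lfloor r/2\rfloor)}B_t(u,\lceil r/2\rceil).
\]
Discard a ball if one of its ingredients was discarded, or if its size estimate shows that it has more than $b_i^5$ vertices. Every ingredient is a subset of the ball, so every ball with at most $b_i^5$ vertices is retained. Retained balls have $\tO(b_i^5)$ vertices.

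Draw $q_i\log^2n$ independent random rankings of the level-$i$ vertices. At each $v$, record the first vertex of each retained ball $B_t(v,r)$ in each ranking. All this takes $\tO(m/w+M+N_ib_i^{10})=\tO(M)$ processors.

Let $\Lambda(x)$ consist of $x$ and the vertices recorded at $x_t$ for time $t$, over all $t\le T$. It has $\tO(\sqrt s)\le s$ entries. It is not copied to $x$, but is read through the pointers $x_t$.

\emph{Proof of (b).} Since $x_T$ is not top, Lemma~\ref{walk} shows that $x_t$ and $y_t$ are adjacent for all $t\ge T_0$. In at most $2I$ rounds does one of them rise. In every other round from $T_0$ on, they have a common level $i<I$, by Observation~\ref{quiet}. The rounds of this kind with a given $i$ are consecutive. By the choice of $T$, there are therefore $t$ and $i$ such that $v=x_t$ and $u=y_t$ are peers of level $i$, and $v$ does not rise in the $W_i$ rounds starting at $t$.

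Lemma~\ref{ball} gives $|B_t(v,R_i)|\le b_i^5\le q_i^{R_i/2}$. Hence some even $r\le R_i-2$ satisfies $|B_t(v,r+2)|\le q_i|B_t(v,r)|$. We have
\[
B_t(v,r)\subseteq B_t(u,r+1)\subseteq B_t(v,r+2),
\]
and all three balls are retained. With probability at least $1/q_i$, the first vertex of the largest ball in a given ranking lies in the smallest. That vertex is then recorded at both $v$ and $u$. All rankings fail with probability at most $e^{-\log^2n}$, and we take a union bound over $x$ and $y$.
\end{proof}

\subsection{Junctions}

For the analysis, fix a breadth-first spanning tree of each component of $G$. Each tree has depth at most $\Delta$. A vertex counts as its own ancestor and descendant. Fix a tier $j$, and put $h:=(2w_j)^\Delta\log^2n$. Since $\Delta\ge4$,
\[
h^\Delta\le w_j^{2\Delta^2+\Delta}\le s_j .
\]

\begin{definition}
A vertex $y$ is a \emph{junction} of a multiset $S$ of vertices if $y\in S$, or if at least $h$ children of $y$ have a descendant in $S$.
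\end{definition}

\begin{lemma}\label{junction}
Let $x_0,\dots,x_k$ be independent samples from a distribution on one component. With probability at least $1-s_j/k$, some ancestor of $x_0$ is a junction of $\{x_1,\dots,x_k\}$.
\end{lemma}

\begin{proof}
Call an index $i$ \emph{exposed} if no ancestor of $x_i$ is a junction of the other $k$ samples. The vertices with exposed indices are distinct, and none is an ancestor of another. Each of their proper ancestors has at most $h$ children with a sample below them. They are thus the leaves of a tree of depth at most $\Delta$ with at most $h$ children per vertex. So at most $h^\Delta\le s_j$ indices are exposed. By symmetry, index $0$ is exposed with probability at most $s_j/(k+1)$.
\end{proof}

\begin{lemma}\label{seen}
Let $y$ be a junction of $S$, and take a labeling of tier $j$ that is independent of $S$ and $y$. With probability $1-n^{-\omega(1)}$, some $x\in S$ is within distance $\Delta$ of $y$ in its sample $H$.
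\end{lemma}

\begin{proof}
If $y\in S$, take $x=y$. Otherwise the tree contains $h$ edge-disjoint paths from $S$ to $y$, each of length at most $\Delta$. Let $P$ be an independent Poisson variable with mean $m/w_j\ge\sqrt m$. Except with probability $e^{-\Omega(\sqrt m)}$, the sample $H$ includes the first $P$ draws. Those draws contain each entry of the edge array independently, with probability $1-e^{-1/w_j}\ge1/(2w_j)$. They contain none of the $h$ paths with probability at most $(1-(2w_j)^{-\Delta})^h\le e^{-\log^2n}$.
\end{proof}

\subsection{The Gathering}

The input of \textsc{gather} is a tier $j<J$, a parameter $\sigma$ with $s_j\le\sigma\le\poly(n)$, and a multiset $F$ of arcs, each within a component of $G$. The arcs need not come from edges of $G$. The output is as follows.
\begin{itemize}
\item Each head $u$ gets a vertex $\psi(u)$ of its component. Either $u$ is declared \emph{lifted} and $\psi(u)$ is an exit of a labeling of tier $j$, or $\psi(u)$ is again a head of $F$.
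\item Each tail $v$ gets a set $Y(v)$ of at most $\sigma^{13}$ vertices of its component.
\end{itemize}
An arc $(v,u)$ is \emph{missed} if $u$ is not lifted and $\psi(u)\notin Y(v)$. All draws below are uniform and independent.

\begin{framed}
\noindent\textsc{gather}$(F,j,\sigma)$: run $\log n$ trials in parallel, each with its own labeling of tier $j$, and keep the trial with the least estimated number of missed arcs. One trial:
\begin{enumerate}
\item Each tail $v$ draws $\sigma^3$ arcs leaving it. Let $S(v)$ be the multiset of their heads.
\item Each head $u$ draws $\sigma^2$ arcs entering it and inspects all $x\in S(v)$, for all their tails $v$. If some such $x$ has an exit, then $u$ is lifted and $\psi(u)$ is such an exit. Otherwise let $Z(u)$ be the union of the lists $\Lambda(x)$.
\item Each tail $v$ draws $\sigma^7$ arcs leaving it. Let $Y(v)$ be the union of $Z(u)$ over their non-lifted heads $u$.
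\item Each non-lifted head $u$ draws $\sigma^2$ arcs entering it. For each $z\in Z(u)$, it estimates how many of them have a tail $v$ with $z\notin Y(v)$. Let $\psi(u)$ be a $z$ with the least estimate.
\item For each value $z$ chosen in Step 4, replace $z$ by the least head that chose it, both in those choices and in the sets $Y(v)$. Delete all other elements of the sets $Y(v)$.
\end{enumerate}
\end{framed}

\begin{lemma}\label{gather}
Suppose $F$ has $k$ endpoints and is independent of the labelings used. Given these labelings, \textsc{gather} takes $O(1)$ time and $\tO(|F|+k\sigma^{21})$ processors. W.h.p.\ at most $|F|/\sigma$ arcs are missed.
\end{lemma}

\begin{proof}
We have $|Z(u)|\le\sigma^6$ and $|Y(v)|\le\sigma^{13}$. So Step 4 needs at most $\sigma^{21}$ comparisons per head, and the resource bounds follow from Lemma~\ref{group}. Step 5 does not change which arcs are missed, so we ignore it.

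Consider one trial. For an arc $e=(v,u)$, let $\delta(e)$ be the least depth of an ancestor of $u$ that is a junction of $S(v)$, or $\infty$ if there is none. Let $\delta^*(u)$ be the minimum of $\delta$ over the arcs that $u$ draws in Step 2. If it is finite, let $y(u)$ be the ancestor of $u$ at that depth. If moreover $u$ is not lifted and $\Lambda(y(u))\cap Z(u)\ne\emptyset$, let $z(u)$ be the least element of this intersection. Finally, let
\[
A(v):=\bigcup\{\Lambda(y): y\text{ is an ancestor of a vertex of }S(v)\}.
\]
Then $|A(v)|\le\sigma^3(\Delta+1)s_j\le\sigma^5$. Call $e=(v,u)$ \emph{unlucky} if
\[
\text{(i) }\delta(e)=\infty,\quad\text{or (ii) }\delta(e)<\delta^*(u),\quad\text{or (iii) }z(u)\text{ is defined and lies in }A(v)\setminus Y(v).
\]

\emph{Few arcs are unlucky.} Let $e$ be a uniformly random arc of $F$. We bound the probability of each condition by $\sigma^{-2}$.
\begin{itemize}
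\item Given $v$, the head $u$ and the members of $S(v)$ are independent and identically distributed. So Lemma~\ref{junction} bounds (i).
\item Given Step 1 and $u$, the function $\delta$ is fixed, and $e$ is exchangeable with the $\sigma^2$ arcs that $u$ draws in Step 2. At most one of these $\sigma^2+1$ arcs has a strictly smaller value than all the others. This bounds (ii).
\item Given the labeling, Steps 1--2 and $v$, the head $u$ is exchangeable with the $\sigma^7$ heads that $v$ draws in Step 3. Condition (iii) requires that $z(u)$ lie in $A(v)$ and be the $z$-value of none of the others. At most $|A(v)|\le\sigma^5$ of the $\sigma^7+1$ heads can have this property. This bounds (iii).
\end{itemize}
By Markov's inequality, with probability at least $1/2$ there are at most $6\sigma^{-2}|F|$ unlucky arcs.

\emph{The other arcs can be served.} By Lemmas \ref{label}(b) and \ref{seen}, the following holds w.h.p.\ for all tails $v$ and all junctions $y$ of $S(v)$: some $x\in S(v)$ has an exit or has $\Lambda(x)\cap\Lambda(y)\neq\emptyset$. Consequently $z(u)$ is defined whenever $u$ is not lifted and $\delta^*(u)$ is finite.

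Suppose $e=(v,u)$ is not unlucky and $u$ is not lifted. Then $\delta^*(u)\le\delta(e)<\infty$. So $y(u)$ is an ancestor of a junction of $S(v)$, and hence of a member of $S(v)$. It follows that $z(u)\in A(v)$. As (iii) fails, $z(u)\in Y(v)$.

\emph{Step 4 does nearly as well as $z(u)$.} For $z\in Z(u)$, let $\mu_u(z)$ be the fraction of the arcs entering $u$ whose tail $v$ has $z\notin Y(v)$. By Chernoff bounds, w.h.p.\ for all $u$ and $z$, the number of such arcs drawn in Step 4 lies between $\sigma^2\mu_u(z)/2-O(\log n)$ and $2\sigma^2\mu_u(z)+O(\log n)$. The estimates are correct within a factor $\tO(1)$. Therefore
\[
\mu_u(\psi(u))=\tO\Big(\sigma^{-2}+\min_{z\in Z(u)}\mu_u(z)\Big).
\]
By the previous paragraph, the minimum is at most the fraction of unlucky arcs among those entering $u$. Summing over $u$, a trial with at most $6\sigma^{-2}|F|$ unlucky arcs misses $\tO(\sigma^{-2}|F|)$ arcs.

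W.h.p.\ some trial is of this kind. The trial we keep is worse by at most a factor $\tO(1)$. Since $\sigma\ge\log^Cn$, it misses at most $|F|/\sigma$ arcs.
\end{proof}

Each procedure below calls \textsc{gather} $\tO(1)$ times. It starts by building $\tO(1)$ independent labelings of every tier, \emph{all in parallel}, in $O(\tau)$ time. Each labeling is reserved for one trial of one call and is not read before that call. So the independence required by Lemma~\ref{gather} holds. By Lemma~\ref{label}(a),
\begin{equation}\label{exits}
\text{the labelings of tier $j$ have at most $m/s_{j+1}^{32}$ exits altogether.}
\end{equation}
In particular, those of tier $J-1$ have none.

\section{An $O(\log d+(\log\log_{m/n}n)^{2/3})$-time Connected Components Algorithm}

\subsection{Algorithmic Framework}

Let $\tau_0:=\max\{2,\lceil L^{2/3}\rceil\}$. An iteration of either loop below is an \emph{attempt}.

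\begin{framed}
\noindent Connected Components algorithm:
\begin{enumerate}
\item If $m/n<\log^Cn$, run \textsc{prepare}. From now on $G$, $n$ and $\rho$ refer to the resulting graph.
\item Draw a list $F$ of $m/\rho^{1/8}$ independent random edges of $G$. For $\tau=\tau_0,2\tau_0,4\tau_0,\dots$, compute $\pi:=\textsc{sparsify}(F,\tau)$ and remove duplicates from $\pi(F)$. Stop when the result fits in an array of length $m/\rho^{2/5}$.
\item \textsc{filter}: list the edges of $G':=\pi(G)$, omitting some duplicates, in an array of length $m/\rho^{1/8}$.
\item For $\tau=\tau_0,2\tau_0,4\tau_0,\dots$, fold $G'$ by $\textsc{sparsify}(G',\tau)$ and run \textsc{shorten} on the distinct non-loop edges of the result. Stop when the combined folding turns all edges of $G'$ into loops.
\end{enumerate}
\end{framed}

\subsection{Edge Reduction}\label{sec:sparsify}

\begin{framed}
\noindent\textsc{sparsify}$(F,\tau)$:
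\begin{enumerate}
\item Run \textsc{climb} on $([n],F)$ with $M=m/\sqrt\rho$, $b=\rho^{1/24}$, the least $I$ such that $b_I\ge s_0^3$, and $T=7(\tau+I+1)+I$. Then run \textsc{finish}.
\item Let $F_0$ consist of both arcs of each image of an edge of $F$ that has both ends in $V^*$.
\item For $j=0,\dots,J-1$: obtain $\psi_j$ from \textsc{gather}$(F_j,j,s_j)$, and let $F_{j+1}$ consist of the arcs $(\psi_j(v),\psi_j(u))$ for which $(v,u)\in F_j$ and both ends are lifted.
\item Let $\pi_J$ be the identity. For $j=J-1,\dots,0$, define $\pi_j(u)$ to be $u$ if $u$ is not an endpoint of $F_j$, to be $\pi_{j+1}(\psi_j(u))$ if $u$ is lifted in call $j$, and to be $\psi_j(u)$ otherwise. Return the folding of Step 1 followed by $\pi_0$.
\end{enumerate}
\end{framed}

\begin{lemma}\label{sparsify}
Let $F$ be a list of at most $m/\rho^{1/8}$ edges, each within a component of $G$. Then \textsc{sparsify} returns a folding $\pi$ in $O(\tau)$ time with $\tO(m/\rho^{1/8})$ processors. W.h.p.:
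\begin{enumerate}
\item[(a)] $\pi(F)$ has $O(m/\sqrt\rho)$ distinct edges;
\item[(b)] if the components of $([n],F)$ have diameter at most $\Delta$, then $\pi(F)$ has $O(m/s_0)$ distinct non-loop edges and at most $m/s_0^{32}$ non-isolated vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
In Step 1 we have $N_0=n$ and $T=O(\tau)$. By Lemma~\ref{count}, $|V^*|\le m/s_0^{32}$. Together with \eqref{exits}, this shows that $F_j$ has at most $m/s_j^{32}$ endpoints and that $F_J$ is empty. The resource bounds follow from \eqref{balance} and Lemmas \ref{label} and \ref{gather}.

Follow an edge of $F_0$ to the last $F_j$ in which it appears. Each $F_j$ contains the reverse of each of its arcs, so we may write the edge there as $(v,u)$ with $u$ not lifted. Its final image is $\{\pi_j(v),\psi_j(u)\}$. Either the arc is missed, or this image is determined by $v$ and an element of $Y(v)$. So the number of distinct final images of edges of $F_0$ is at most
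\[
\sum_{j<J}\Big(\frac{|F_j|}{s_j}+\frac{m}{s_j^{32}}\,s_j^{13}\Big)=O(m/s_0).
\]
Under the hypothesis of (b), Lemma~\ref{finish} shows that every other edge of $F$ becomes a loop. Also, every non-isolated vertex of $\pi(F)$ then lies in $\pi_0(V^*)$. This proves (b).

For (a), take an edge of $F$ that does not enter $F_0$. Its ends are never both top. Since $T>2I$, there is a round in which neither end rises. By Observation~\ref{quiet}, one end is then in the table of the other. That table cell determines the final image of the edge, and there are at most $M$ table cells over all rounds.
\end{proof}

\begin{lemma}\label{filter}
W.h.p., whichever folding $\pi$ is accepted in Step 2 of the main algorithm, \textsc{filter} can be carried out in $O(1)$ time with $O(m)$ processors.
\end{lemma}

\begin{proof}
Let $x:=m/\rho^{2/5}\ge n$. Consider all pairs consisting of a map $\pi:[n]\to[n]$ and a set $E'$ of at most $x$ edges. There are $\exp(O(x\log n))$ of them. A pair \emph{covers} an edge of $G$ if $\pi$ maps that edge into $E'$.

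A fixed pair that leaves more than $m/\rho^{1/4}$ edges uncovered covers all of $F$ with probability at most $\exp(-m/\rho^{3/8})$. Since $2/5>3/8$ and $\rho\ge\log^Cn$, w.h.p.\ no such pair covers all of $F$. So the accepted $\pi$, with $E'=\pi(F)$, leaves at most $m/\rho^{1/4}$ edges uncovered. It remains to find and compact them.

We store $E'$ in a two-level hash table in the manner of \cite{FKS84}. Draw an independent uniform $r_u\in[x]$ for each vertex $u$. Put the edge $\{u,v\}$, where $u\le v$, in bucket $(r_u+v)\bmod x$. Each $u$ contributes at most one edge to a given bucket, independently, and the expected load is at most $1$. So w.h.p.\ all loads are $O(\log n)$. Each bucket tries $O(\log n)$ universal hash functions into $\log^3n$ cells in parallel and keeps an injective one. The construction uses $\tO(x)$ processors. Afterwards one processor per edge of $G$ tests coverage in $O(1)$ time.

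Now view the edge array as a matrix with $\rho^{1/4}$ rows, and shift each row cyclically by an independent random amount. The expected number of uncovered edges in a column is at most $1$, so w.h.p.\ every column has $O(\log n)$ of them. Apply Lemma~\ref{ragde} to each column. The images of the uncovered edges, together with $E'$, then occupy $\tO(m/\rho^{1/4})\le m/\rho^{1/8}$ cells.
\end{proof}

\subsection{Diameter Reduction}\label{sec:shorten}

The procedure \textsc{shorten} maintains a graph with edge set $E$ and a loop at every vertex. It only adds vertices and edges, and every added edge lies within a component of $G$. Each vertex has a tier, initially $0$. In Steps 1--4 below, degrees, neighbors and tiers refer to the start of the round.

\begin{framed}
\noindent One round of \textsc{shorten}:
\begin{enumerate}
\item For each vertex $v$, of tier $j$ say, choose a power of two $D(v)$ that is at least $\max\{\deg v,s_j^{30}\}$ and at most $\tO(1)$ times that. Let $\mathrm{home}(v)$ contain $v$, and also one neighbor of higher tier if there is one. Let $Y^*(v):=\emptyset$.
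\item In parallel for each tier $j$ and each power of two $D\ge s_j^{30}$, let $F$ be the set of arcs $(v,u)$ between vertices of tier $j$ with $\min\{D(v),D(u)\}=D$.
\begin{enumerate}
\item Repeat $30$ times: call \textsc{gather}$(F,j,D^{1/30})$, add each $\psi(u)$ to $\mathrm{home}(u)$ and each $Y(v)$ to $Y^*(v)$, and keep only the missed arcs in $F$.
\item Call the arcs still in $F$ \emph{leftover}. For each, take an end $v$ with $D(v)=D$, and join the other end to all neighbors of $v$.
\end{enumerate}
\item For each $v$, join every two vertices of $Y^*(v)$.
\item For each edge $\{u,v\}$ present at the start of the round, including loops, join every vertex of $\mathrm{home}(u)$ to every vertex of $\mathrm{home}(v)$.
\item For each $u$ lifted in a call of tier $j$, raise the tier of $\psi(u)$ to at least $j+1$. Remove duplicate edges.
\end{enumerate}
\end{framed}

We run $t^*:=13(\tau+J+1)=O(\tau)$ rounds. In the next two lemmas, the input is as in Lemma~\ref{sparsify}(b): it has $O(m/s_0)$ edges, at most $m/s_0^{32}$ vertices, and components of diameter at most $\Delta$. If $J=0$ it is empty, and there is nothing to do.

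\begin{lemma}\label{space}
W.h.p.\ each round takes $O(1)$ time and $\tO(m/\rho)$ processors, and all tiers stay below $J$.
\end{lemma}

\begin{proof}
A new vertex enters only as an exit. So by \eqref{exits} there are always at most $m/s_j^{32}$ vertices of tier $j$, and there are none of tier $J$. Let $Q:=|E|+m/s_0$ at the start of a round. Then $\sum_vD(v)=\tO(Q)$.

Every endpoint $v$ in a call with parameter $D^{1/30}$ has $D(v)\ge D$. By Lemma~\ref{gather}, each of the $\tO(1)$ calls therefore uses $\tO(Q)$ processors. The thirty calls for a pair $(j,D)$ shrink $F$ by a factor of at least $D$, and each leftover arc creates at most $D$ edges. So Step 2(b) creates $O(|E|)$ edges in total.

Next, $|Y^*(v)|\le30\sum_{D\le D(v)}D^{13/30}=O(\sqrt{D(v)})$, where the sum is over powers of two. So Step 3 creates $\tO(Q)$ edges. Finally, $|\mathrm{home}(v)|=O(\log n)$, so Step 4 creates $\tO(|E|)$ edges.

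By Lemma~\ref{group}, the round takes $O(1)$ time with $\tO(Q)$ processors. It multiplies $Q$ by $\tO(1)$. Since $s_0=\rho^{8^\tau}$ and $\rho\ge\log^Cn$, we always have $Q\le(\log n)^{O(\tau)}m/s_0\le m/\rho$.
\end{proof}

\begin{lemma}\label{diameter}
W.h.p., after $t^*$ rounds, any two vertices in one component of the input of \textsc{shorten} are within distance $2t^*+3$.
\end{lemma}

\begin{proof}
Give a vertex of tier $j$ weight $2^{J-j}$. Start with a shortest path between the two vertices. Its weight is at most $2^{\tau+J+1}$. In each round, as long as the current walk has at least five vertices, cut it into consecutive windows of five to nine vertices. We change each window $v_1,v_2,\dots$ by the first of the following rules that applies.

\begin{enumerate}
\item \emph{The tiers in the window are not all equal.} Then some vertex of least tier has a neighbor of higher tier. Replace it by its home of higher tier.
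\item \emph{One of the arcs $(v_3,v_2)$ and $(v_3,v_4)$ is leftover.} Then Step 2(b) joins the predecessor and the successor of one of $v_2,v_3,v_4$. Delete that vertex.
\item \emph{One of $v_2$ and $v_4$ is lifted in some call.} Replace it by the exit it received, which is a home of higher tier.
\item \emph{Otherwise.} Each of the two arcs was not missed in some call, and its head was not lifted. So there are $v_2'\in\mathrm{home}(v_2)$ and $v_4'\in\mathrm{home}(v_4)$, both in $Y^*(v_3)$. They are heads in calls of the window's tier, so they have that tier. Step 3 joins them. Replace $v_2,v_3,v_4$ by $v_2',v_4'$.
\end{enumerate}

All other consecutive pairs of the new sequence, within windows and between them, are homes of the two ends of an old edge. Step 4 joins them, so the sequence is a walk. Each window loses at least half the weight of its heaviest vertex, and hence at least $1/18$ of its weight.

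Since $(17/18)^{13}<1/2$, the walk has at most four vertices within $t^*$ rounds. In each round, each end of the walk moves only to one of its homes. It is joined to that home by Step 4 applied to its loop. Edges are never removed, and the bound follows.
\end{proof}

To finish \textsc{shorten}, label each input vertex with its own identifier and each added vertex with $\infty$. For $2t^*+3$ steps, let every vertex take the least label among its neighbors, using Lemma~\ref{group}. Return the map that sends each input vertex to its label and fixes all other vertices. This map is always a folding. By Lemma~\ref{diameter} and Observation~\ref{fold}, w.h.p.\ it is constant on each component of the input, because different components of the input lie in different components of $G$.

\subsection{Sparse Inputs}\label{sec:prepare}

It remains to describe \textsc{prepare}. Here $m<n\log^Cn$, so $\lambda:=\log\log n=O(L)$. Put
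\[
N:=n/\lambda^{100},\qquad p:=\lambda^{-3},\qquad B:=\log^{C+4}n,\qquad R:=2\lceil\log B\rceil+4 .
\]

\begin{lemma}\label{girth}
Let $X$ be a graph on at most $N$ vertices, and let $H$ contain each edge of $X$ independently with probability $p$. W.h.p., all but $4N/p$ edges of $X$ either have their ends within distance $R$ in $H$, or have an end whose ball of radius $R$ in $H$ has more than $B$ vertices.
\end{lemma}

\begin{proof}
Scan the edges, maintaining a subgraph $A\subseteq H$ that is initially empty. If the current edge has one of the two properties with respect to $A$, it also has it with respect to $H$, and we skip it. Otherwise we \emph{test} it: we reveal whether it is in $H$, and if so add it to $A$.

The girth of $A$ exceeds $R+1$. Suppose $A$ has a subgraph of minimum degree at least $3$, and let $u$ be an end of the edge of that subgraph added last. Just before that edge was added, $u$ already had at least $2^{R/2}>B$ vertices within distance $R/2$. So the edge would have been skipped, a contradiction. Hence $A$ has at most $2N$ edges. Each test succeeds independently with probability $p$, so by a Chernoff bound there are w.h.p.\ at most $4N/p$ tests.
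\end{proof}

Every run of \textsc{climb} below uses $M=m/\lambda^3$, $b=\lambda^8$, and the least $I$ with $b_I\ge B$. Thus $I=O(\log\lambda)$ and $N\le N_0$. A \emph{$\tau$-run} has $T=7(\tau+I+1)+I$ rounds.

\begin{framed}
\noindent\textsc{prepare}:
\begin{enumerate}
\item Apply Lemma~\ref{fls}(a) a constant number of times, renaming the non-isolated vertices by Lemma~\ref{bh} each time, to obtain a graph $X$ on at most $N$ vertices.
\item Sample $H$ as in Lemma~\ref{girth} and compact it. Make each vertex top with probability $(\log^2n)/B$. Do a $\lceil\log R\rceil$-run on $H$, and fold $X$ accordingly.
\item Let $X'$ consist of the distinct edges of $X$ between non-top vertices, together with one edge to a top neighbor for each non-top vertex that has one. Compact $X'$.
\item For $\tau=1,2,4,\dots\le\lambda$: do a $\tau$-run on $X'$, starting its top vertices at level $I$ and the others at level $0$, and then run \textsc{finish}. If every non-loop image of an edge of $X'$ has both ends in $V^*$, fold $X$ accordingly and stop.
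\item If no run succeeds, apply Lemma~\ref{fls}(b) to the input with $\beta=B$.
\end{enumerate}
\end{framed}

\begin{lemma}\label{prepare}
W.h.p., \textsc{prepare} takes $O(\log d+\poly(\log\lambda))$ time and $O(m)$ work, and leaves at most $n/\log^{C+1}n$ non-isolated vertices.
\end{lemma}

\begin{proof}
W.h.p.\ every ball of radius $R$ in $H$ with more than $B$ vertices contains a vertex that starts as top. By Lemma~\ref{finish}, its center becomes top in Step 2. By Lemma~\ref{walk}, two vertices within distance $R$ in $H$ become adjacent or both top.

So, apart from loops and the $4N/p$ exceptions of Lemma~\ref{girth}, every edge between non-top vertices of the folded $X$ is an edge of the final graph of that run. That graph has at most $|H|+M$ edges. Hence $X'$ has $O(m/\lambda^3)$ edges.

Steps 1--3 take $\poly(\log\lambda)$ time and $O(m)$ work, by Lemmas \ref{bh} and \ref{fls}. Step 4 has $O(\lambda)$ rounds in all, each with $O(m/\lambda^3)$ processors. Step 5 does $O(m)$ work.

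A component of $X'$ without a top vertex is a whole component of the folded $X$, so it has diameter at most $d$. In any other component of $X'$, every vertex is within distance $d$ of a top vertex. To see this, take a shortest path in $X$ to a nearest top vertex, and replace its last edge by the edge retained in Step 3.

By Lemma~\ref{finish}, Step 4 therefore succeeds as soon as $2^\tau\ge d$. It takes $O(\log d+\log^2\lambda)$ time. Step 5 is reached only if $\log d>\lambda/2$, and it then takes $O(\lambda)=O(\log d)$ time and leaves at most $n/B$ non-isolated vertices.

If Step 4 succeeds, every component of $X'$ with a top vertex is mapped into $V^*$. Every other component is mapped into $V^*$ or to a vertex that is isolated in the image of $X$. By Lemma~\ref{count} and a Chernoff bound,
\[
|V^*|=O\big((n\log^2n)/B+m/B^{12}\big)\le n/\log^{C+1}n .\qedhere
\]
\end{proof}

We rename the remaining vertices into $[n/\log^Cn]$ by Lemma~\ref{bh}. Loops at discarded vertices are moved to a fixed vertex, so the edge array keeps its length $m$. The new graph satisfies the density assumption of \S\ref{sec:skip}, and neither $d$ nor $L$ has increased.

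\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{prepare}, Step 1 takes $O(\log d+L^{2/3})$ time and $O(m)$ work. It changes $n$ by only a polylogarithmic factor, so the meaning of high probability is unchanged.

Let $\tau^*$ be the first term of $\tau_0,2\tau_0,\dots$ with $2^{\tau^*}\ge d$. Then $\tau^*=O(\log d+L^{2/3})$. By Lemma~\ref{sparsify}(a), the loop of Step 2 stops w.h.p.\ at $\tau^*$ or earlier. By Lemma~\ref{filter}, Step 3 takes $O(1)$ time and $O(m)$ work.

By Observation~\ref{fold}, the components of $G'$ have diameter at most $d$. So Lemma~\ref{sparsify}(b) and Lemmas \ref{space} and \ref{diameter} apply to the attempt with $\tau^*$ in Step 4. That loop too stops w.h.p.\ at $\tau^*$ or earlier.

An attempt with parameter $\tau$, successful or not, is allotted $O(\tau)$ time and $\tO(m/\rho^{1/8})$ processors and words. It accesses the edge array of $G$ only to draw samples. The attempts therefore take $O(\tau^*)$ time altogether. Since $\tau^*=O(\log n)$ and $\rho\ge\log^Cn$, they do $\tO(m/\rho^{1/8})=O(m)$ work. No step uses more than $O(m)$ processors or words.

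The output is the composition of the foldings of Steps 1, 2 and 4. It is a folding that turns every edge into a loop. Hence two vertices receive the same label if and only if they are in the same component.
\end{proof}

\end{document}
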